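\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ip}[1]{\langle#1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Failure of scattering below Gevrey-3]{On the failure of scattering for the Vlasov--Poisson system below Gevrey-3 regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that nonlinear Landau damping on the torus, in the sense of rapid decay and scattering in Sobolev norms, fails for generic data in every Gevrey class of index $s>3$. This holds for both signs of the interaction, and arbitrarily close to the vacuum or to a Maxwellian. In particular the index $3$ in the known damping theorems is optimal.
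\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Vlasov--Poisson system}

Let $\T=\R/2\pi\mathbb{Z}$. We study nonnegative solutions $f(t,x,v)$, $(x,v)\in\T\times\R$, of
\begin{equation}\label{VP}
\partial_tf+v\partial_xf+E\partial_vf=0,\qquad \partial_xE=q(\rho-\bar\rho),\qquad \int_\T E\,dx=0,\qquad\rho=\int_\R f\,dv.
\end{equation}
Here $\bar\rho$ is the mean of $\rho$, and $q=1$ in the electrostatic case, $q=-1$ in the gravitational case. Smooth solutions are global. The basic asymptotic question is whether they behave like free transport, so that the density relaxes quickly and the \emph{profile}
\[
\gamma(t,x,v):=f(t,x+tv,v)
\]
converges in a strong norm.

In $\R^3$ the answer is positive near the vacuum, up to a logarithmic correction \cite{BD,CK}. Ionescu, Pausader, Wang and Widmayer \cite{IPWW1} showed that three derivatives and one spatial moment of $\sqrt f$ suffice, and singled out regularity in $v$ as the decisive hypothesis; see also \cite{Big,FOPW,Pan}. On the torus, regularity in $v$ is the only source of decay, and much more of it has been needed. Mouhot and Villani \cite{MV} proved damping for analytic and some Gevrey perturbations of Penrose-stable equilibria. This was extended to all Gevrey indices $s<3$ in \cite{BMM,GNR1}, and to $s=3$ in \cite{IPWW2}.

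The index $3$ is predicted by the analysis of plasma echoes in \cite{MV}. To our knowledge, it has remained open whether it is a true threshold, and even whether the conclusions of these theorems can fail for a small $C^\infty$ perturbation. Lin and Zeng \cite{LZ} found undamped waves close to equilibria in $H^\sigma$, $\sigma<3/2$. The closest earlier result is due to Bedrossian \cite{Bed}. He constructed small Sobolev perturbations of certain backgrounds which produce arbitrarily many echoes on a long finite time interval. Zillinger \cite{Zil} identified Gevrey-3 as a threshold for a linearized problem, and Deng and Masmoudi \cite{DM} proved a related long-time instability for the Couette flow. In the other direction, Sobolev data do damp for the Vlasov--HMF model \cite{FR}, and some data with infinitely many echoes damp as well \cite{GNR2}.

\subsection{Main result}

For $s>1$, $\lambda>0$ and an integer $p$, define the complete metric space
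\[
\mathcal X:=\{f\ge0:\ \|f\|_{\mathcal G}<\infty\},\qquad \|f\|_{\mathcal G}:=\sum_{\alpha\in\mathbb N^2}\frac{\lambda^{|\alpha|}}{(|\alpha|!)^s}\|\ip v^p\partial_{x,v}^\alpha f\|_{L^2}.
\]

\begin{theorem}\label{Main}
Let $q=\pm1$ and $s>3$. There is an integer $N=N(s)$ such that the following holds for all $\lambda>0$ and $p\ge N$. For every initial datum in a dense $G_\delta$ subset of $\mathcal X$, the solution of \eqref{VP} satisfies
\begin{equation}\label{Fail}
\limsup_{t\to\infty}\,t^N\|\rho(t)-\bar\rho\|_{L^\infty}=\infty,\qquad \limsup_{t\to\infty}\|\ip v\gamma(t)\|_{H^{N+2}}=\infty.
\end{equation}
\end{theorem}

\begin{corollary}\label{Cor}
Let $s>3$, and let $\mu(v)\in\mathcal X$ be any homogeneous equilibrium, for instance a Maxwellian or the vacuum. There are nonnegative data, arbitrarily close to $\mu$ in $\|\cdot\|_{\mathcal G}$, for which \eqref{Fail} holds. The same is true on $\T^d\times\R^d$, for every $d$, near the Maxwellians and the vacuum.
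\end{corollary}

The first statement is immediate from the theorem. For the second, multiply a one-dimensional solution by a normalized Gaussian in $(v_2,\dots,v_d)$.

\begin{remark}
\noindent
\begin{enumerate}
\item Near a Penrose-stable equilibrium, all small data of index $s\le3$ scatter and $\rho-\bar\rho$ decays at a stretched exponential rate \cite{IPWW2}. The linearized equation has such a rate for every $s$. Theorem \ref{Main} shows that the nonlinear statement is false for each $s>3$.
\item The finite regularity theory of \cite{IPWW1} has no periodic counterpart, even near the vacuum.
\item No smallness is assumed, and no stability or instability of the background.
\item The theorem also holds for generic nonnegative data in $\ip v^{-p}H^\sigma$, $\sigma\ge3$. Indeed $\mathcal X$ embeds continuously and densely in that cone, and the sets \eqref{FM} below remain closed there. This is of interest when $\sigma\ge N+2$.
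\item We do not prove that $E(t)$ fails to tend to zero. Slow algebraic decay and weak convergence of $f$ are not excluded, and our $N(s)$ is large and tends to infinity as $s\downarrow3$. Genericity is proved only for $d=1$. The large data problem in $\R^3$ (see \cite{Wang} for recent progress) is not addressed.
\end{enumerate}
\end{remark}

\subsection{Method}

The second assertion in \eqref{Fail} follows from the first. Indeed, a bound on $\|\ip v\gamma\|_{H^{N+2}}$ gives $|\rho_k(t)|\lesssim|kt|^{-N-2}$ for the Fourier coefficients of $\rho$ with $k\ne0$. By Baire's theorem, it is therefore enough to show that each closed set
\begin{equation}\label{FM}
\mathcal F_M:=\{f_0\in\mathcal X:\ \|\partial_xE(t)\|_{L^\infty}\le M\ip t^{-N}\text{ for all }t\ge0\}
\end{equation}
has empty interior. This reduction is familiar from the study of growing Sobolev norms \cite{Han}.

Suppose that $\mathcal F_M$ contains a ball. Then some solution in the ball converges to a profile $g$ which depends on $x$. At times $t\approx T$, an echo transfers a perturbation from the mode $k$ to a nearby lower mode, with a gain of order $T/k^2$. A chain of $\sqrt T$ echoes should thus amplify a perturbation of frequency $T^{3/2}$ by $e^{c\sqrt T}$. This is the heuristic behind the index $3$ \cite{MV,BMM}. The difficulty is that $g$ is unknown and only finitely smooth. All errors are polynomial in $T$, and they are amplified exponentially by chains other than the one being followed.

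We therefore never follow a chain for more than a bounded number of echoes, and we count solutions instead. Up to small powers of $T$, the argument has three parts.
\begin{itemize}
\item Each of $T^{1/2}$ short time intervals carries $T^{3/2}$ independent sources that are amplified by a large power of $T$ (Proposition \ref{Lower}).
\item On all of $[T,2T]$, a solution is determined by its source and by only $T^{3/2}$ further numbers, with a smaller polynomial loss (Proposition \ref{Upper}).
\item Every external source of size $e^{-T^{1/2}}$ can be imitated by a perturbation of the initial datum which is small in $\mathcal G$ (Proposition \ref{Shadow}).
\end{itemize}
Switching sources on and off gives $2^{T^2}$ solutions. Two of them have almost the same numbers, and this contradicts the amplification on the first interval where their sources differ. The last step is in the spirit of Mandache's entropy argument for inverse problems \cite{Man}.

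Section \ref{Prelim} fixes the reference solution and the echo operator. Section \ref{Lin} contains the two linear counts. In Section \ref{NAI} we study forced solutions, and in Section \ref{NAII} we complete the proof.

\section{Notations and preliminary estimates}\label{Prelim}

We write $u_k$ for the Fourier coefficients of $u$ in $x$, and $\widehat u(k,\eta)=\int e^{-i\eta v}u_k(v)dv$. Thus $\|u\|_{L^2}^2=\sum_k\int|\widehat u|^2d\eta$. We set
\[
\|u\|_{j,m}:=\sum_{|\alpha|\le j}\|\ip v^m\partial^\alpha u\|_{L^\infty}.
\]
For an interval $I'$, let $H(I')$ be the space of real functions $e\in L^2(I'\times\T)$ with mean zero in $x$, with norm $\|e\|^2=\sum_{k\neq0}\int_{I'}|e_k|^2dt$.

We use the classical one-dimensional Cauchy theory, which follows from the bound of $E$ by the mass and Gr\"onwall's lemma. Let $m\ge2$. Nonnegative data with $\|f\|_{j,m}<\infty$ for all $j$ launch unique global solutions in both time directions, also in the presence of an external field in $L^1_tC^\infty_x$. On bounded time intervals, the solution depends continuously in $\|\cdot\|_{0,m}$ on the datum and on the external field. In particular $\mathcal F_M$ is closed. The profile solves
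\begin{equation}\label{Profile}
\partial_t\gamma+E(t,x+tv)(\partial_v-t\partial_x)\gamma=0,\qquad E_k(t)=\frac q{ik}\widehat\gamma(t,k,kt).
\end{equation}

Since $s>3$, we can fix $\delta\in(0,10^{-2})$ such that
\begin{equation}\label{delta}
\frac{1+12\delta}{s-1}<\frac12-8\delta,
\end{equation}
and we put $n=\lceil100/\delta\rceil$, $N=40n$ and $\bar p=p+2$.

\subsection{Propagation of analyticity}

Analyticity is known to propagate \cite{Ben}. We need the radius to decrease only polynomially when the field decays. Let
\[
\Theta_r(u):=\sum_{\alpha\ne0}\frac{r^{|\alpha|}}{\alpha!}\|\partial^\alpha u\|_{0,\bar p}.
\]

\begin{lemma}\label{Analytic}
For every $A>0$ there is $c>0$ with the following property. Let $t_*\ge1$, and let $f$ be a smooth solution of \eqref{VP} on $[0,t_*]$ with $\|\partial_xE(t)\|_{L^\infty}\le A\ip t^{-3}$. If $\Theta_r(f)\le ct_*^{-3}$ at one of the times $0,t_*$, then $\Theta_{cr/t_*}(f)\le1$ at the other.
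\end{lemma}

\begin{proof}
The function $f(t_*-t,x,-v)$ is also a solution. So we may assume that the hypothesis holds at $t=0$, and that $\|\partial_xE\|_{L^\infty}+\ip{t_*}^{-3}\le\beta(t)$, where $\beta$ is either $(A+1)\ip t^{-3}$ or $(A+1)\ip{t_*-t}^{-3}$. Solve $y''=\beta y$ with $y(t_*)=-y'(t_*)=1$. In both cases, Gr\"onwall's lemma shows that $y$ and $-y'$ lie between $1$ and $C_0t_*$ on $[0,t_*]$. For $m\ge1$ set
\[
(r_1,r_2)=\frac r{C_0t_*}(y,-y'),\qquad N_{ij}=\|\partial_x^i\partial_v^jf\|_{0,\bar p},\qquad\Theta=\sum_{1\le i+j\le m}\frac{r_1^ir_2^j}{i!j!}N_{ij}.
\]
Differentiating \eqref{VP} and integrating along characteristics gives
\[
\dot N_{ij}\le\bar p\|E\|_{L^\infty}N_{ij}+jN_{i+1,j-1}+\sum_{l=1}^i\binom il\|\partial_x^lE\|_{L^\infty}N_{i-l,j+1}.
\]
Also $\sum_{l=1}^m r_1^l\|\partial_x^lE\|_{L^\infty}/l!\le r_1(\|\partial_xE\|_{L^\infty}+C\Theta)$. Hence
\[
\dot\Theta\le\bar p\|E\|_{L^\infty}\Theta+(\dot r_1+r_2)\,\partial_{r_1}\Theta+\big(\dot r_2+r_1\|\partial_xE\|_{L^\infty}+Cr_1\Theta\big)\,\partial_{r_2}\Theta.
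\]
We have $\dot r_1=-r_2$ and $\dot r_2=-\beta r_1$. So the last two terms are nonpositive as long as $C\Theta\le\ip{t_*}^{-3}$. Since $\int\|E\|_{L^\infty}dt\lesssim A$, this condition persists if $c$ is small. We conclude by letting $m\to\infty$.
\end{proof}

\subsection{The reference solution}

From now on we assume, for a contradiction, that $\mathcal F_M$ has nonempty interior in $\mathcal X$. We choose an interior point $f^0_0$ such that:
\begin{itemize}
\item $\Theta_r(f_0^0)<\infty$ for some $r>0$, and $f^0_0\approx\ip v^{-\bar p}$;
\item $f_0^0$ attains its maximum at exactly one point.
\end{itemize}
Such functions are dense in $\mathcal X$. To see this, multiply a given datum by $e^{-\epsilon v^2}$, apply the heat flow for a short time, and add a small multiple of $\ip v^{-\bar p}$. Then multiply by $1+\epsilon'(\cos(x-x_0)+e^{-(v-v_0)^2})$, where $(x_0,v_0)$ is a maximum point. Each operation is arbitrarily small in $\mathcal G$, by the Leibniz rule and dominated convergence.

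Let $f^0,\gamma^0,E^0$ be the corresponding solution, profile and field. All constants below may depend on this solution and on the fixed parameters.

\begin{lemma}\label{Ref}
For $t\ge1$ we have $\Theta_{ct^{-4}}(f^0(t))\le1$ and $f^0(t)\ge c\ip v^{-\bar p}$. There is a function $g$ such that
\[
\|\gamma^0(t)\|_{n+1,\bar p}\lesssim1,\qquad\|\gamma^0(t)-g\|_{n,\bar p}\lesssim t^{-10n}.
\]
Moreover $g_{-m}\not\equiv0$ for some $m\ge1$.
\end{lemma}

\begin{proof}
For small $r$ we have $\Theta_r(f^0_0)\lesssim r$, so the first bound follows from Lemma \ref{Analytic}. The second holds because $\int_0^\infty\|E^0\|_{L^\infty}dt<\infty$.

The first bound gives $\|\partial_x^j\rho^0\|_{L^\infty}\lesssim_jt^{4j}$. Interpolating with \eqref{FM}, we get $\|E^0\|_{C^{n+1}}\lesssim t^{4n-N/2}$. The vector field in \eqref{Profile} is therefore $O(t^{-14n})$ in $C^{n+1}$, which gives the bounds on $\gamma^0$. It also shows that $g$ is the composition of $f_0^0$ with a bi-Lipschitz homeomorphism. So $g$ has exactly one maximum point, and cannot be independent of $x$.
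\end{proof}

\subsection{The echo operator}

Let $T$ be large. The symbol $o(1)$ refers to $T\to\infty$. We set
\[
t_1=T^\delta,\qquad I=[t_1,2T],\qquad J=[T,2T],\qquad K=T^{1/2+\delta},\qquad a=\exp(-T^{1/2-8\delta}).
\]
Linearizing \eqref{Profile} at $g$ leads to the operator on $H(I)$ given by
\begin{equation}\label{K0}
(\K_0e)_k(t):=-q\sum_{\ell\ne0}\int_I(t-t')_+\,\widehat g(k-\ell,kt-\ell t')\,e_\ell(t')\,dt'.
\end{equation}
By Lemma \ref{Ref},
\begin{equation}\label{gdecay}
|\widehat g(m,\zeta)|+|\partial_\zeta\widehat g(m,\zeta)|\lesssim\ip{m,\zeta}^{-n}.
\end{equation}
Let $\K_1$ be defined in the same way, with $\widehat g(m,\zeta)$ replaced by $\widehat g(m,\zeta)\mathbf 1_{|\zeta|\le\sqrt T}$. A superscript $I'$ denotes the compression of an operator to $H(I')$. We write $P_{\le K}$ and $P_{>K}$ for the restrictions to $|k|\le K$ and $|k|>K$.

\begin{lemma}\label{Schur}
In operator norm,
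\[
\|\K_0\|\lesssim T,\qquad\|P_{>K}\K_0\|\lesssim T^{-2\delta},\qquad\|\K_0-\K_1\|\le T^{-20},\qquad\|\partial_tP_{\le K}\K_0\|\le T^3.
\]
\end{lemma}

\begin{proof}
Since $|k|\,|t-t'|\le|kt-\ell t'|+2T|k-\ell|$, the kernel of $\K_0$ is bounded by
\[
CT|k|^{-1}\ip{k-\ell}^{1-n/2}\ip{kt-\ell t'}^{1-n/2}.
\]
Its integral in $t$ or in $t'$ is at most $CTk^{-2}\ip{k-\ell}^{2-n/2}$. Schur's test gives the first two bounds. It gives the third when restricted to $|kt-\ell t'|>\sqrt T$. For the last one, write
\begin{equation}\label{K0phys}
(\K_0e)_k(t)=-\frac q{2\pi}\int_{t_1}^t(t-t')\iint e(t',x+t'v)\,g(x,v)\,e^{-ik(x+tv)}dx\,dv\,dt'.
\end{equation}
This shows that $|\partial_t(\K_0e)_k|\lesssim|k|T^{3/2}\|e\|$.
\end{proof}

\section{Linear analysis: counting the unstable modes}\label{Lin}

In this section we use the variable $\eta=kt$, which is almost conserved along an echo chain.

\subsection{Few modes on the long interval}

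\begin{proposition}\label{Upper}
There is an orthogonal projection $\Pi$ on $H(J)$, of rank at most $T^{3/2+4\delta}$, such that $\|(1-\Pi)e\|\le T^4\|(1-\K_0^J)e\|$ for all $e\in H(J)$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the spectral projection of $(1-\K_0^J)^*(1-\K_0^J)$ on $[0,T^{-8}]$. Only its rank has to be estimated. Let $e$ belong to its range, so that $\|(1-\K_0^J)e\|\le T^{-4}\|e\|$.

\medskip\noindent\textbf{Step 1: reduction to a differential equation.}
Since $e$ is real, it is determined by its modes $k\ge1$. For these, let $F_k$ be the $k$-th mode of $(1-\K_0^J)e$ with the terms $\ell<0$ of \eqref{K0} omitted. The omitted terms have $|kt-\ell t'|\ge2T$. So $\|F\|\le T^{-3}\|e\|$, by the proof of Lemma \ref{Schur}.

Let $\Omega=\{(k,\eta):k\ge1,\ \eta/k\in J\}$, and define functions $y$ and $z=-i\partial_vy$ of $(x,v)$ by
\[
\widehat y(k,\eta)=k^{-2}e_k(\eta/k)\mathbf 1_\Omega,\qquad\widehat z=\eta\,\widehat y.
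\]
Then $\|y\|+\|\partial_xy\|\lesssim T^{-1}\|z\|$, and $\|z\|^2=\sum_{k\ge1}k^{-1}\int_Jt^2|e_k|^2dt$. By Lemma \ref{Schur}, $\|P_{>K}e\|=o(1)\|e\|$. Therefore
\begin{equation}\label{ez}
\|e\|\lesssim\|z\|,\qquad\|F\|\lesssim T^{-3}\|z\|.
\end{equation}

In \eqref{K0} put $t=\eta/k$, $t'=\eta'/\ell$, $m=\ell-k$ and $\zeta=\eta-\eta'$. On $\Omega$ we find
\[
kF_k(\eta/k)=k^3\widehat y+q\sum_{\ell\ge1}\int(m\eta'+\ell\zeta)_+\,\widehat g(-m,\zeta)\,\widehat y(\ell,\eta')\,d\eta'.
\]
The difference $(m\eta'+\ell\zeta)_+-m_+\eta'$ is bounded by $\ell|\zeta|$, and its derivative in $\eta$ is bounded by $\ell$. By \eqref{gdecay} and Young's inequality, we obtain
\begin{equation}\label{PDE}
k^3\widehat y+\widehat{\tau z}+\mathfrak r=kF_k(\eta/k)\ \text{ on }\Omega,\qquad\|\mathfrak r\|+\|\partial_\eta\mathfrak r\|\lesssim T^{-1}\|z\|,
\end{equation}
where
\[
\tau(x,v):=2\pi q\sum_{m\ge1}m\,g_{-m}(v)e^{-imx}.
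\]
With $n_1=\lceil3/\delta\rceil$, Lemma \ref{Ref} gives $\|\tau\|_{n_1,n_1}\lesssim1$.

\medskip\noindent\textbf{Step 2: localization.}
We claim that
\begin{equation}\label{Loc}
\|P_{>K}z\|+\|\mathbf 1_{|v|>T^\delta}z\|=o(1)\|z\|.
\end{equation}
By \eqref{PDE}, on $\Omega$ we have $\widehat z=z_1+z_2+z_3$, where
\[
z_1=-\eta k^{-3}\widehat{\tau z},\qquad z_2=-\eta k^{-3}\mathfrak r,\qquad z_3=\eta k^{-2}F_k(\eta/k).
\]
Since $\eta k^{-3}\le2Tk^{-2}$ and $\|z_3\|\lesssim T^{-2}\|z\|$, the bound for $P_{>K}z$ follows.

Consider Sobolev norms in $\eta$ on the intervals $kJ$, square summed in $k$. In these norms $\|z_2\|_{H^1}\lesssim\|z\|$ and $\|z_1\|_{H^{n_1}}\lesssim T\|z\|$. Also $\|z_1\|\lesssim\|z\|$, because $z_1=\widehat z-z_2-z_3$. Interpolation gives $\|z_1+z_2\|_{H^1}\lesssim T^{\delta/3}\|z\|$.

If $u\in H^1$ on an interval of length at least one is extended by zero, an integration by parts gives $\|\mathbf 1_{|v|>V}\check u\|\lesssim V^{-1/2}\|u\|_{H^1}$ for $V\ge1$. With $V=T^\delta$, this proves \eqref{Loc}.

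\medskip\noindent\textbf{Step 3: freezing the coefficients.}
Fix a real Schwartz function $\chi$ with $\|\chi\|_{L^2}=1$ and Fourier support in $[-1,1]$. We use the wave packet transform of \cite{CF} in the variable $v$:
\[
Wu(v_0,\eta_0;x):=\int u(x,v)\,T^{1/4}\chi\big(\sqrt T(v-v_0)\big)e^{-i\eta_0v}dv.
\]
It is an isometry into $L^2(dx\,dv_0\,d\eta_0/2\pi)$. Its value at $\eta_0$ involves $\widehat u$ only where $|\eta-\eta_0|\le\sqrt T$. Integration by parts and the Lipschitz bound on $\tau$ give
\begin{equation}\label{Freeze}
\|Wz-\eta_0Wy\|+\|W(\tau z)-\tau(x,v_0)Wz\|\lesssim T^{-1/2}\|z\|.
\end{equation}
Let $\mathcal B=\{|v_0|\le2T^\delta,\ T/2\le\eta_0\le3KT\}$. By \eqref{Loc},
\begin{equation}\label{OutB}
\|\mathbf 1_{\mathcal B^c}Wz\|=o(1)\|z\|.
\end{equation}

Fix $(v_0,\eta_0)\in\mathcal B$. As functions of $x$, both $Wy$ and $Wz$ belong to the space $\mathcal Y$ of trigonometric polynomials with frequencies in
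\[
\mathcal I=\{k\ge1:\ kT\le\eta_0+\sqrt T,\ 2kT\ge\eta_0-\sqrt T\}\subset[\eta_0/3T,\,4K].
\]
Let $\mathcal I^\circ$ be $\mathcal I$ without its endpoints. For $k\in\mathcal I^\circ$, the interval $kJ$ contains $[\eta_0-\sqrt T,\eta_0+\sqrt T]$, so we may apply $W$ to \eqref{PDE} on these modes. On $\mathcal Y$ define
\[
\widetilde L=i\partial_x^3+\eta_0\tau(x,v_0),\qquad L=P_{\mathcal I^\circ}\widetilde L.
\]
For $k\le4K$, the right side of \eqref{PDE} has norm $O(K^{3/2}T^{-3}\|z\|)$ by \eqref{ez}. Together with \eqref{Freeze}, this gives
\begin{equation}\label{LW}
\|\mathbf 1_{\mathcal B}\,LWy\|\lesssim T^{-1/2}\|z\|.
\end{equation}

\medskip\noindent\textbf{Step 4: an estimate for the frozen operator.}
Let $\nu=T^{3/2+\delta}/\eta_0$. We claim that, on a subspace of $\mathcal Y$ of codimension $O(\nu+T^\delta)$,
\begin{equation}\label{ODE}
\|LY\|_{L^2(\T)}\ge T^{-1/2+\delta/2}\,\eta_0\|Y\|_{L^2(\T)}.
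\end{equation}

Cut $\T$ into $O(\nu+T^\delta)$ arcs of length at most $\min(\nu^{-1},T^{-\delta})$. On each arc, $\operatorname{Im}\tau(\cdot,v_0)$ is within $T^{-1}$ of a polynomial of degree less than $n_1$. Cut again where this polynomial changes sign. We obtain $O(\nu+T^\delta)$ arcs $[x_-,x_+]$, on each of which either $\operatorname{Im}\tau\ge-T^{-1}$ or $\operatorname{Im}\tau\le T^{-1}$. Put $w=\nu(x-x_-)$ in the first case and $w=\nu(x-x_+)$ in the second. Then $|w|\le1$, $w'=\nu$ and $w\operatorname{Im}\tau\ge-T^{-1}$.

We require that $Y=Y'=0$ at the endpoints of all arcs. We also require that $Y$ has no frequency within distance $T^\delta+1$ of the endpoints of $\mathcal I$. Integrating by parts on each arc, as in Kato's smoothing estimate \cite{Kato}, we get
\[
\operatorname{Im}\int\widetilde LY\,w\overline Y\,dx=\frac32\nu\|Y'\|^2+\eta_0\int w\operatorname{Im}\tau\,|Y|^2dx\ge\Big(\frac16T^{-1/2+\delta}-T^{-1}\Big)\eta_0\|Y\|^2.
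\]
Here we used $\|Y'\|\ge(\eta_0/3T)\|Y\|$. The second requirement gives
\[
\|(\widetilde L-L)Y\|\lesssim\eta_0\|Y\|\sum_{m\ge T^\delta}m|g_{-m}(v_0)|\lesssim T^{-1}\eta_0\|Y\|.
\]
This proves \eqref{ODE}.

\medskip\noindent\textbf{Step 5: the count.}
Let $\pi=\pi(v_0,\eta_0)$ be the projection of $\mathcal Y$ onto the singular vectors of $L$ with singular value less than $T^{-1/2+\delta/2}\eta_0$. By Step 4, its rank is $O(\nu+T^\delta)$. By \eqref{LW},
\[
\|\mathbf 1_{\mathcal B}(1-\pi)\eta_0Wy\|\lesssim T^{-\delta/2}\|z\|.
\]
With \eqref{Freeze} and \eqref{OutB}, we conclude that
\[
\|z\|\le2\|\mathbf 1_{\mathcal B}\,\pi Wz\|.
\]

The map $e\mapsto z$ is real linear and injective. Take a finite family $z^j$ in its image which is orthonormal for the real inner product. For a unit vector $Y\in\mathcal Y$, the functional $z\mapsto\ip{Wz(v_0,\eta_0),Y}$ has norm one. So Bessel's inequality gives $\sum_j\|\pi Wz^j(v_0,\eta_0)\|^2\le2\operatorname{rank}\pi$. Summing over $j$ and integrating, we obtain
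\[
\operatorname{rank}\Pi\lesssim\iint_{\mathcal B}\Big(\frac{T^{3/2+\delta}}{\eta_0}+T^\delta\Big)dv_0\,d\eta_0\lesssim T^{3/2+3\delta}.\qedhere
\]
\end{proof}

\subsection{Many modes on each short interval}

\begin{proposition}\label{Lower}
Let $J'=[t_*,t_*+T^{1/2+2\delta}]\subset J$. There is a subspace $Z\subset H(J')$, of dimension at least $cT^{3/2-\delta}$, consisting of bounded functions with modes $|k|\le K$, such that
\[
\|(1-\K_0^{J'})^*\varphi\|\le T^{-10}\|\varphi\|\qquad\text{for all }\varphi\in Z.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{Schur}, it suffices to prove the estimate for $\K_1$, with $T^{-11}$ in place of $T^{-10}$. On $J'$, the kernel of $\K_1$ with $k\ge1$ vanishes unless $\ell\ge k$, since otherwise $kt-\ell t'\ge T$. We may therefore work with positive modes, and add the complex conjugate at the end.

Make the unitary change of variables $u_k(\eta)=k^{-1/2}e_k(\eta/k)$. Then the adjoint of $\K_1^{J'}$ is $B=\sum_{m\ge0}B_m$, where $B_m$ maps the mode $k$ to the mode $\ell=k+m$. Its kernel, from $\eta$ to $\eta'$, is
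\begin{equation}\label{Bm}
-q(k\ell)^{-3/2}(m\eta'+\ell\zeta)_+\,\overline{\widehat g(-m,\zeta)}\,\mathbf 1_{|\zeta|\le\sqrt T}\,\mathbf 1_{\eta'/\ell\in J'},\qquad\zeta=\eta-\eta'.
\end{equation}
Let $m_0\ge1$ be the least integer with $g_{-m_0}\not\equiv0$, and let $\sigma=\lceil6/\delta\rceil$. Fix an integer $k_0\in[T^{1/2-\delta},2T^{1/2-\delta}]$, and put
\[
\Gamma=t_*/k_0^2\approx T^{2\delta},\qquad\Lambda=(k_0t_*,\,k_0t_*+T).
\]
For $\eta'\in\Lambda$, the condition $\eta'/\ell\in J'$ holds when $k_0-\sigma m_0\le\ell\le k_0$, and fails when $\ell>k_0$.

Let $\psi$ be supported on the mode $k_0-\sigma m_0$ and in the middle third of $\Lambda$. Define
\[
\varphi=\sum_{i=0}^{2\sigma}B^i\psi.
\]
Each application of $B$ enlarges the support in $\eta$ by at most $\sqrt T$. So all the functions $B^i\psi$, $i\le2\sigma+1$, are supported in $\Lambda$ and on the modes between $k_0-\sigma m_0$ and $k_0$. On these functions, \eqref{Bm} and \eqref{gdecay} give the following.
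\begin{itemize}
\item $\|B_0\|\lesssim k_0^{-2}$, $\|B_m\|\lesssim\Gamma$, and $B_m=0$ for $0<m<m_0$.
\item As long as the new mode is at most $k_0$, the operator $\Gamma^{-1}B_{m_0}$ acts on inverse Fourier transforms as multiplication by $-2\pi qm_0\overline{g_{-m_0}(v)}$, up to $o(1)$ in norm.
\end{itemize}
A nonzero product of the $B_m$ applied to $\psi$ has at most $\sigma$ factors with $m>0$. Hence $\|B^{2\sigma+1}\psi\|\lesssim\Gamma^\sigma k_0^{-2\sigma-2}\|\psi\|$, and
\begin{equation}\label{Res}
\|(1-B)\varphi\|\le2\|\psi\|.
\end{equation}
The mode $k_0$ of $\varphi$ equals $B_{m_0}^\sigma\psi$, plus products which contain $B_0$ or have fewer than $\sigma$ factors with $m>0$. Therefore
\begin{equation}\label{Gain}
\|\varphi\|\ge\Gamma^\sigma\big(c\|\overline{g_{-m_0}}^{\,\sigma}\check\psi\|-o(1)\|\psi\|\big).
\end{equation}

Choose $v_*$ with $g_{-m_0}(v_*)\ne0$, and $\psi_0\in C_c^\infty((0,1))$ with $\check\psi_0(v_*)\ne0$. Choose an integer $L_0$ so large that neither function vanishes on $[v_*,v_*+2\pi/L_0]$. We take $\psi=\sum_jc_j\psi_0(\eta-L_0j)$, using the translates supported in the middle third of $\Lambda$. These functions form a space of dimension at least $cT$. Since $\check\psi=\check\psi_0\sum_jc_je^{iL_0jv}$, Parseval's identity on $[v_*,v_*+2\pi/L_0]$ gives $\|\overline{g_{-m_0}}^{\,\sigma}\check\psi\|\gtrsim\|\psi\|$. As $\Gamma^\sigma\gtrsim T^{12}$, \eqref{Res} and \eqref{Gain} show that $\psi\mapsto\varphi$ is injective and that $\|(1-B)\varphi\|\le T^{-11}\|\varphi\|$.

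The intervals $\Lambda$ for different $k_0$ are disjoint. The estimate therefore holds on the direct sum over all $k_0$, which has the required dimension.
\end{proof}

\section{Nonlinear analysis I: forced solutions}\label{NAI}

\subsection{Perturbations of the initial datum}

Let $\mathcal L\subset H(I)$ be the finite-dimensional space of real linear combinations of
\[
\cos\big(\pi j(t-t_1)/|I|\big)e^{ikx},\qquad1\le|k|\le K,\quad0\le j\le T^5.
\]
Let $P$ be the orthogonal projection onto $\mathcal L$, and $Q=1-P$. For $u\in H^1(I)$, the part of the cosine series with $j>T^5$ has norm at most $T^{-4}\|u'\|$. So Lemma \ref{Schur} gives
\begin{equation}\label{QK}
\|Q\K_0\|=o(1).
\end{equation}

Extend $\varphi\in\mathcal L$ to $t\in\R$ by its formula. Fix $\vartheta\in C_c^\infty((-3,3))$ equal to $1$ on $[-2,2]$, and define the real function $h=\mathcal R\varphi$ by
\[
\widehat h(k,\eta)=iqk\,\vartheta\big(\eta/(kT)\big)\varphi_k(\eta/k)\quad(k\ne0),\qquad\widehat h(0,\eta)=0.
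\]
The field that $h$ generates under free transport is exactly $\varphi$:
\begin{equation}\label{Free}
\frac q{ik}\widehat h(k,kt)=\varphi_k(t),\qquad t\in I.
\end{equation}
The support of $\widehat h$ lies in $\{|k|\le K,\ |\eta|\le3KT\}$, and each derivative in $\eta$ costs at most a factor $CT^4$. Hence
\begin{equation}\label{hbounds}
\|h\|_{L^1}\le T^5\|\varphi\|,\qquad\|\partial^\alpha[h(x-t_1v,v)]\|_{0,\bar p}\le T^C(8KT)^{|\alpha|}\|\varphi\|.
\end{equation}

\begin{lemma}\label{Data}
Let $\varphi\in\mathcal L$ with $\|\varphi\|\le T^3a$. The solution of \eqref{VP} whose profile at time $t_1$ is $\gamma^0(t_1)+\mathcal R\varphi$ has its initial datum in $\mathcal F_M$.
\end{lemma}

\begin{proof}
Call this solution $f$. It is nonnegative at time $t_1$ by Lemma \ref{Ref} and \eqref{hbounds}, hence at all times. The difference $w=f-f^0$ solves
\[
(\partial_t+v\partial_x+E\partial_v)w=-(E-E^0)\partial_vf^0.
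\]
Here $\|E-E^0\|_{W^{1,\infty}}\lesssim\|w\|_{0,\bar p}$ and $\|\partial_vf^0\|_{0,\bar p}\lesssim\ip t$. Gr\"onwall's lemma gives
\[
\|w(t)\|_{0,\bar p}\le e^{Ct_1^2}T^Ca\le a^{1/2},\qquad0\le t\le t_1.
\]
In particular $\|\partial_xE\|_{L^\infty}\le(M+1)\ip t^{-3}$ on $[0,t_1]$.

Let $r=T^{-1-10\delta}$. By Lemma \ref{Ref} and \eqref{hbounds},
\[
\Theta_r(f(t_1))\le Crt_1^4+T^Ca\exp(16T^{1/2-9\delta})=o(t_1^{-3}).
\]
Apply Lemma \ref{Analytic} backward in time. With $R=T^{1+12\delta}$, we obtain
\[
\|\partial^\alpha w(0)\|_{0,\bar p}\lesssim|\alpha|!\,R^{|\alpha|}.
\]
In $\iint(1+v^{2p})|\partial^\alpha w(0)|^2$, integrate by parts to move all derivatives off one factor. This gives $\|\ip v^p\partial^\alpha w(0)\|_{L^2}\lesssim a^{1/4}(4R)^{|\alpha|}|\alpha|!$. Therefore
\[
\|w(0)\|_{\mathcal G}\lesssim a^{1/4}\sum_{j\ge0}(j+1)\frac{(4\lambda R)^j}{(j!)^{s-1}}\lesssim\exp\Big(-\frac14T^{1/2-8\delta}+CT^{\frac{1+12\delta}{s-1}}\Big).
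\]
By \eqref{delta}, this tends to zero. Since $f_0^0$ is an interior point of $\mathcal F_M$, the lemma follows.
\end{proof}

This is the only place where we use $s>3$.

\subsection{Differences of forced solutions}

Given a function $h$ and an external field $S\in H(I)$ which is smooth in $x$, the \emph{forced solution} $(\gamma,E)$ on $I$ is defined by
\[
\partial_t\gamma+E(t,x+tv)(\partial_v-t\partial_x)\gamma=0,\qquad E_k=\frac q{ik}\widehat\gamma(t,k,kt)+S_k,\qquad\gamma(t_1)=\gamma^0(t_1)+h.
\]
We call it \emph{admissible} if
\begin{equation}\label{Adm}
\|h\|_{2,2}+\int_I\|E(t)\|_{W^{1,\infty}}dt\le T^{-100}.
\end{equation}
In that case, the flow of the transport equation between any two times in $I$ is within $CT^{-98}$ of the identity in $C^1$. By Lemma \ref{Ref}, it follows that
\begin{equation}\label{Close}
\|\gamma(t)-g\|_{1,2}\lesssim T^{-98},\qquad t\in I.
\end{equation}

\begin{lemma}\label{Diff}
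For two admissible forced solutions, the difference $e=E^1-E^2$ satisfies
\begin{equation}\label{Volterra}
e=\K e+\Sigma(h^1-h^2)+S^1-S^2.
\end{equation}
Here $\K$ and $\Sigma$ are linear operators, depending on the two solutions, such that
\[
\|\K-\K_0\|\le T^{-40},\qquad\|\Sigma\mathcal R\varphi-\varphi\|\le T^{-40}\|\varphi\|\quad(\varphi\in\mathcal L).
\]
The operator $\K$ is causal: $\|\K u(t)\|_{L^2}\lesssim T\int_{t_1}^t\|u(t')\|_{L^2}dt'$. For fixed $\gamma^2$, the operators $\K$ and $\Sigma\mathcal R$ depend continuously in norm on $E^1\in L^1_tW^{1,\infty}_x$.
\end{lemma}

\begin{proof}
The function $\gamma^1-\gamma^2$ is transported by the flow of $E^1$, with source $-e(t,x+tv)(\partial_v-t\partial_x)\gamma^2$. Let $X(t;t',x,v)$ be the position at time $t$ of the characteristic of $E^1$ which passes through $(x+t'v,v)$ at time $t'$. The flow preserves area, so Duhamel's formula gives \eqref{Volterra} with
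\begin{align*}
(\K u)_k(t)&=-\frac q{2\pi ik}\int_{t_1}^t\iint u(t',x+t'v)\,(\partial_v-t'\partial_x)\gamma^2(t',x,v)\,e^{-ikX(t;t',x,v)}dx\,dv\,dt',\\
(\Sigma h)_k(t)&=\frac q{2\pi ik}\iint h(x,v)\,e^{-ikX(t;t_1,x,v)}dx\,dv.
\end{align*}
The causal bound is immediate. If we replace $\gamma^2$ by $g$ and $X$ by $x+tv$, an integration by parts turns the first formula into \eqref{K0phys}, and the second becomes the left side of \eqref{Free}.

By \eqref{Adm}, $|X-x-tv|\lesssim T^{-99}$. Together with \eqref{Close}, this gives
\[
|((\K-\K_0)u)_k(t)|\lesssim\frac T{|k|}\Big(T^{-98}+\min(1,|k|T^{-99})\Big)T^{1/2}\|u\|.
\]
Since $\sum_{k\ne0}k^{-2}\min(1,k^2\epsilon^2)\lesssim\epsilon$, we get $\|\K-\K_0\|\lesssim T^{-47}$. In the same way, $\|\Sigma\mathcal R\varphi-\varphi\|\lesssim T^{-49}\|\mathcal R\varphi\|_{L^1}$, and we use \eqref{hbounds}. The same estimates, applied to the flows of two fields, give the continuity.
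\end{proof}

\subsection{Removing the external field}

We now show that the bound in \eqref{FM} passes to solutions with a very small external field.

\begin{proposition}\label{Shadow}
Let $S\in H(I)$ be bounded, with modes $|k|\le K$ and $\|S\|\le Ta$. Then the forced solution with $h=0$ and external field $S$ is admissible, and its field satisfies $\|E^S\|\le1$.
\end{proposition}

\begin{proof}
Let $\mathcal D=\{\varphi\in\mathcal L:\|\varphi\|\le T^3a\}$. For $\varphi\in\mathcal D$, let $E^{[\varphi]}$ be the field of the unforced solution of Lemma \ref{Data}. Its datum is in $\mathcal F_M$, so
\begin{equation}\label{True}
\sup_{t\in I}\|E^{[\varphi]}\|_{W^{1,\infty}}\lesssim t_1^{-N}\le T^{-1000}.
\end{equation}
In particular this solution is admissible.

\medskip\noindent\textbf{Step 1.}
Assume that the forced solution is admissible. We claim that there is $\varphi\in\mathcal D$ with
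\begin{equation}\label{Shadowed}
\|E^{[\varphi]}-E^S\|\le3Ta.
\end{equation}
For $\varphi\in\mathcal D$, let $\K$ and $\Sigma$ be the operators of Lemma \ref{Diff} for $E^1=E^{[\varphi]}$ and $E^2=E^S$. Consider the \emph{linear} problem
\begin{equation}\label{Control}
u=\K u+\Sigma\mathcal R\varphi'-S,\qquad Pu=0,\qquad\varphi'\in\mathcal L.
\end{equation}
Write $\Sigma\mathcal R=1+\mathcal E$, where $\|\mathcal E\|\le T^{-40}$. Then \eqref{Control} is equivalent to
\[
u=Q\K u+Q\mathcal E\varphi'-QS,\qquad\varphi'=PS-P\K u-P\mathcal E\varphi'.
\]
By \eqref{QK}, $\|Q\K\|\le1/2$. So the first equation determines $u$ from $\varphi'$, with $\|u\|\le2(\|S\|+T^{-40}\|\varphi'\|)$. Since $\|\K\|\lesssim T$, the second equation is then a contraction in $\varphi'$. Thus \eqref{Control} has a unique solution, and
\[
\|\varphi'\|\lesssim T\|S\|,\qquad\|u\|\le3Ta.
\]
The map $\varphi\mapsto\varphi'$ is continuous from $\mathcal D$ to itself. By Brouwer's theorem it has a fixed point $\varphi$. For this $\varphi$, both $u$ and $E^{[\varphi]}-E^S$ solve \eqref{Volterra}. They coincide, by causality and Gr\"onwall's lemma. This proves \eqref{Shadowed}.

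\medskip\noindent\textbf{Step 2.}
For $\theta\in[0,1]$, let $A(\theta)=\int_I\|E^{\theta S}\|_{W^{1,\infty}}dt$. This function is continuous, and $A(0)\le T^{-200}$ by \eqref{True}. Suppose that $A(\theta)\le T^{-100}$. Then Step 1 applies to $\theta S$. By \eqref{Close}, the second derivatives in $x$ of $E^{\theta S}$ and $E^{[\varphi]}$ are bounded by $T$ in $L^2_tL^\infty_x$. For functions with mean zero,
\[
\|u\|_{W^{1,\infty}}\lesssim\|u\|_{L^2}^{2/5}\|u''\|_{L^\infty}^{3/5}.
\]
So \eqref{Shadowed} and \eqref{True} give $A(\theta)\le T^{-200}+T^Ca^{2/5}\le T^{-150}$. By continuity, this bound holds for all $\theta\in[0,1]$. Finally, $\|E^S\|\le1$ by \eqref{True} and \eqref{Shadowed}.
\end{proof}

\section{Nonlinear analysis II: the counting argument}\label{NAII}

\begin{proof}[Proof of Theorem \ref{Main}]
It remains to contradict the assumption that $\mathcal F_M$ has an interior point.

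Choose consecutive intervals $J_1,\dots,J_b\subset J$ of length $T^{1/2+2\delta}$, where $b=\lfloor T^{1/2-2\delta}\rfloor$. For each of them, take an orthonormal family of $\lfloor cT^{3/2-\delta}\rfloor$ elements of the space $Z_j$ given by Proposition \ref{Lower}, extended by zero to $I$. Together these form an orthonormal family $\varphi^1,\dots,\varphi^D$, with $D\approx T^{2-3\delta}$. For $\omega\in\{0,1\}^D$, let $E^\omega$ be the field of the forced solution with
\[
h=0,\qquad S^\omega=a\sum_{i=1}^D\omega_i\varphi^i.
\]
We have $\|S^\omega\|\le Ta$. By Proposition \ref{Shadow}, all these solutions are admissible and $\|E^\omega\|\le1$.

Let $\Pi$ be the projection of Proposition \ref{Upper}, and $d\le T^{3/2+4\delta}$ its rank. The unit ball of its range can be covered by $(3/a)^d$ balls of radius $a$, and
\[
(3/a)^d\le\exp(2T^{2-4\delta})<2^D.
\]
So there are $\omega\ne\omega'$ for which $e=E^\omega-E^{\omega'}$ satisfies $\|\Pi(e|_J)\|\le2a$. Put $S=S^\omega-S^{\omega'}$, so that $\|S\|\le Ta$. By Lemma \ref{Diff}, $(1-\K)e=S$. By causality, $e$ vanishes before time $T$. Proposition \ref{Upper} now gives
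\[
\|e\|\le2a+T^4\big(\|S\|+T^{-40}\|e\|\big),\qquad\text{hence}\qquad\|e\|\le3T^5a.
\]

Let $J_j$ be the first interval on which $S$ is not zero, and let $S_j\in Z_j$ be the restriction of $S$ to it. Then $\|S_j\|\ge a$. By causality $e$ vanishes before $J_j$, so $(1-\K^{J_j})(e|_{J_j})=S_j$. By Proposition \ref{Lower} and Lemma \ref{Diff},
\[
\|S_j\|^2=\big\langle e|_{J_j},(1-\K^{J_j})^*S_j\big\rangle\le(T^{-10}+T^{-40})\|e\|\,\|S_j\|.
\]
Thus $\|e\|\ge\frac12T^{10}a$, which is incompatible with $\|e\|\le3T^5a$ for large $T$.

Every $\mathcal F_M$ is therefore nowhere dense. The set $\mathcal X\setminus\bigcup_{M\in\mathbb N}\mathcal F_M$ is a dense $G_\delta$, and \eqref{Fail} holds on it.
\end{proof}

\end{document}
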